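\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\perf}{^{\rm perf}}

\begin{document}

\title{What do intersection numbers determine?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A function field of dimension at least 3 over an algebraically closed field is determined, up to purely inseparable extensions, by the intersection numbers of the divisor classes on its projective models. In dimension at least 2, the pseudoeffective cone determines it in the same sense. Over $\C$, in dimension at least 3, so does the cohomology ring of the space of places.
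\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A {\it function field} is a finitely generated extension $K$ of an algebraically closed field $k$; its transcendence degree is denoted by $\dim K$. A {\it model} of $K$ is a normal, projective $k$-variety $X$ with $k(X)=K$. The numerical classes of Cartier divisors on all the models form one vector space
$$
N(K):=\varinjlim\nolimits_X N^1(X)_{\Q}.
$$
If $\dim K=n$, this space carries an $n$-linear intersection form, a nef cone and a pseudoeffective cone. For surfaces it is the Picard--Manin space \cite[Chap.V]{manin}, through which the Cremona group acts on an infinite dimensional hyperbolic space \cite{cantat}. In general it is the space of Cartier b-divisor classes \cite{bfj, df}.

We solve the two Torelli problems for $N(K)$.
\begin{itemize}
\item Can $K$ be recovered from the numerical structure on $N(K)$?
\item Does every symmetry of this structure come from a symmetry of $K$?
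\end{itemize}

Several examples limit what one can hope for.
\begin{itemize}
\item One model is not enough. Smooth hypersurfaces of a given degree in $\PP^4$ all have the same $N^1$, with the same form and cones.
\item If $\dim K=1$ then $N(K)=\Q$.
\item For a smooth, projective surface $S$, the space $N(k(S))$ is the orthogonal sum of $N^1(S)_\Q$ and of $|k|$ lines spanned by classes of square $-1$. So the form on $N(k(S))$ says no more than the form on $N^1(S)_\Q$.
\item Conjugation by an automorphism of $k$ changes no intersection number. We can recover $K$ only as an abstract field.
\item A finite, purely inseparable extension induces an isomorphism on $N(K)$. So every isomorphism of perfect closures $\psi:K\perf\cong L\perf$ gives a map $\psi_*:N(K)\cong N(L)$; see (\ref{insep.say}). In characteristic 0 we set $K\perf:=K$.
\end{itemize}

There are no further obstacles. The first theorem assumes nothing about positivity, integral structure or the canonical class.

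\begin{thm}\label{form.thm}
Let $K/k$ and $L/l$ be function fields of dimension $n\geq 3$. Let $\Phi:N(K)\to N(L)$ be a linear bijection that multiplies the intersection form by a nonzero constant. Then $\Phi=\lambda\psi_*$ for some $\lambda\in\Q^\times$ and some field isomorphism $\psi:K\perf\cong L\perf$.
\end{thm}

We deduce it from the next result, which does not mention intersection numbers and which also holds for surfaces.

\begin{thm}\label{cone.thm}
Let $K/k$ and $L/l$ be function fields with $\dim K\geq 2$. Let $\Phi:N(K)\to N(L)$ be a linear bijection that maps the pseudoeffective cone onto the pseudoeffective cone. Then $\Phi=\lambda\psi_*$ for some $\lambda\in\Q_{>0}$ and some field isomorphism $\psi:K\perf\cong L\perf$.

Here $\psi$ is unique in characteristic $0$, and unique up to a power of Frobenius in positive characteristic.
\end{thm}

In particular, we get a description of the image of the Picard--Manin representation.

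\begin{cor}\label{surf.cor}
Let $K/k$ be a function field of dimension $2$ and characteristic $0$. The group of isometries of $N(K)$ that preserve the nef cone is $\Aut(K)$. For $K=k(x,y)$ this is the semidirect product of the Cremona group and $\Aut(k)$.
\end{cor}

Over $\C$ there is a topological version. The $\C$-valued places of $K$ form the compact space $\varprojlim_X X(\C)$, whose \v{C}ech cohomology is
$$
H^*(K):=\varinjlim\nolimits_X H^*\bigl(X(\C),\Q\bigr).
$$
In dimensions 1 and 2 this ring is constant in smooth, projective families. In higher dimensions it sees all the moduli.

\begin{thm}\label{coh.thm}
Let $K,L$ be function fields over $\C$ with $\dim K\geq 3$. If $H^*(K)$ and $H^*(L)$ are isomorphic as graded rings, then $K$ and $L$ are isomorphic as fields.
\end{thm}

\begin{say}[Earlier work]
Manin showed that the birational group of a surface acts faithfully on its Picard--Manin space \cite[Chap.V]{manin}. We know of no earlier answer to the two problems above. The closest results reconstruct $K$ from data of other kinds.

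The group $K^\times/k^\times$, with the relation of algebraic dependence, determines $K$ if $\dim K\geq 2$; see Bogomolov--Tschinkel \cite{bt} and Cadoret--Pirutka \cite{cp}. For $\dim K\geq 5$, algebraic dependence alone determines $K\perf$ \cite{eh, gis}. The Torelli theorem of Topaz \cite{topaz} uses the mixed Hodge structure and the cup product on the cohomology of the generic point. By contrast, (\ref{coh.thm}) involves no Hodge structure.

Koll\'ar \cite{kol20} and Koll\'ar--Lieblich--Olsson--Sawin \cite{klos} recover normal, projective varieties of characteristic 0 from their Zariski topology, under restrictions on the dimension. Castle--O'Gorman \cite{co} treat uncountable, algebraically closed fields of any characteristic. The Zariski topology of $\PP^2$ over $\bar{\mathbb F}_p$ does not even determine $p$ \cite{wk}, while (\ref{cone.thm}) covers this case too.

Two techniques from these papers are used below. One is to recognize pencils and their members from the way divisors intersect; see \cite[Sec.12]{kol20} and \cite{klos}. The other is to obtain the field isomorphism from a definability statement; see \cite{co}, where this argument is traced back to Poizat.
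\end{say}

\begin{say}[Terminology and notation]
The non-standard terms are the following.

{\it Attracts,} (\ref{rigid.defn}).

{\it Good model,} a substitute for a smooth model (\ref{good.say}).

{\it Lives on, meet, exceptional,} (\ref{div.say}).

{\it Pencil, member, presentation,} (\ref{pencil.defn}) and (\ref{pres.defn}).

{\it Rigid, thick,} (\ref{rigid.defn}).

$\alpha\succeq\beta$ means that $\alpha-\beta$ is pseudoeffective. A map $\Phi$ as in (\ref{cone.thm}) is called an {\it order isomorphism.}
\end{say}

\medskip
{\bf Introduction to Sections~\ref{exc.sec}--\ref{order.sec}}
\medskip

These sections prove (\ref{cone.thm}). A pseudoeffective class may contain many effective divisors, or none, so an order isomorphism does not obviously act on divisors. We give a condition, stated in terms of $\succeq$ alone, that forces a class to contain exactly one effective divisor (\ref{rigid.prop}). There are enough such {\it rigid} classes: every member of a pencil breaks into two rigid pieces on a suitable model (\ref{span.cor}). From the order we then read off
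\begin{enumerate}
\item which rigid divisors have a common point (\ref{pres.defn}),
\item the pencils (\ref{pencil.prop}),
\item their members and the incidences between them (\ref{members.cor}), and
\item the field $K\perf$ (\ref{field.prop}).
\end{enumerate}

\medskip
{\bf Introduction to Sections~\ref{nef.sec}--\ref{anc.sec}}
\medskip

By the Hodge index theorem, the quadratic form $\beta\mapsto\beta^2\cdot\alpha_1\cdots\alpha_{n-2}$ has at most one positive direction when the $\alpha_i$ are nef. If $n\geq 3$ and $\beta$ ranges over all models, this has a converse (\ref{nef.prop}). For instance, let $\alpha$ be negative on a curve in a threefold. Then the exceptional divisors over that curve give arbitrarily many positive directions. So the form determines the nef cone up to sign, and (\ref{form.thm}) follows. Section~\ref{coh.sec} reduces (\ref{coh.thm}) to (\ref{form.thm}).

The known results that we rely on are stated in Section~\ref{anc.sec}.

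\section{Conjectures}

Two natural variants are not proved here. Our passage from the nef cone to the pseudoeffective cone uses the intersection form. This should be unnecessary.

\begin{conj}
Theorem (\ref{cone.thm}) also holds with the nef cone in place of the pseudoeffective cone.
\end{conj}

The proof of (\ref{coh.thm}) depends on signatures, so it says nothing about $\ell$-adic coefficients.

\begin{conj}
Theorem (\ref{coh.thm}) also holds for the graded $\Q_\ell$-algebra $H^*(K)\otimes\Q_\ell$.
\end{conj}

\section{Exceptional divisors}\label{exc.sec}

From now on $K/k$ is a function field of dimension $n\geq 2$.

\begin{say}[Divisors on a function field]\label{div.say}
A {\it divisor} is an element of the direct limit $\Div(K)$ of the groups of $\Q$-Cartier $\Q$-divisors on the models. Its class in $N(K)$ is denoted by $[D]$. A divisor or a class {\it lives on} $X$ if it comes from the model $X$. Pull-backs are omitted from the notation.

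The letter $v$ always denotes the valuation given by a prime divisor on some model, and $v(D)$ is the corresponding coefficient of $D$. Thus $D$ is effective, written $D\geq 0$, iff $v(D)\geq 0$ for every $v$. We write $D>0$ if also $D\neq 0$. In that case $-[D]$ is not pseudoeffective.

A nonzero fractional ideal sheaf $J$ on a model becomes invertible on its normalized blow-up. So it defines a divisor $D$ with $v(D)=v(J)$ for every $v$. We use this in two ways.
\begin{enumerate}
\item A closed point $x\in X$ gives a divisor $E_x>0$, defined by its maximal ideal. If $D\geq 0$ lives on $X$, $mD$ is Cartier and $x\in\supp D$, then $E_x\leq mD$.
\item Sums of fractional ideals show that the coefficientwise minimum of finitely many divisors is a divisor. Set $D^+:=\max(D,0)$ and $D^-:=\max(-D,0)$.
\end{enumerate}
Effective divisors $D_1,\dots,D_r$ {\it meet} if $\min_i D_i>0$. Equivalently, their supports have a common point on any model where they all live.

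A divisor $B$ is {\it exceptional} over $X$ if $v(B)=0$ for every prime divisor of $X$. Then $B^+$ and $B^-$ are also exceptional. A good model $X$ (\ref{good.say}) is $\Q$-factorial, so every divisor is the sum of one that lives on $X$ and one that is exceptional over $X$.
\end{say}

The case $\delta=0$ of the next lemma is well known.

\begin{lem}\label{exc.lem}
Let $\delta$ be a class that lives on $X$, and $B$ a divisor that is exceptional over $X$. If $\delta+[B]\succeq 0$ then $\delta\succeq[B^-]$. In particular:
\begin{enumerate}
\item If $[B]\succeq 0$ then $B\geq 0$. If $[B]=0$ then $B=0$.
\item If $X$ is good and $[D]$ lives on $X$, then $D$ lives on $X$.
\end{enumerate}
\end{lem}

Proof. Let $H$ be ample on $X$ and $\epsilon>0$ rational. Let $\Delta$ be a divisor on $X$ of class $\delta+\epsilon[H]$. Since $\Delta+B$ is big, we may change $\Delta$ by $\Q$-linear equivalence so that $\Delta+B\geq 0$. The coefficients of $\Delta$ on $X$ are then nonnegative, hence $\Delta\geq 0$. Thus $\Delta\geq\max(-B,0)=B^-$. Now let $\epsilon\to 0$.

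Taking $\delta=0$ gives (1). For (2), write $D=\Delta+B$ where $\Delta$ lives on $X$ and $B$ is exceptional. Then $\delta:=[B]$ lives on $X$. The equations $\delta+[-B]=0$ and $-\delta+[B]=0$ give $\delta\succeq[B^+]$ and $-\delta\succeq[B^-]$. Adding them shows that $B^++B^-=0$. \qed

\section{Rigid classes}\label{rigid.sec}

\begin{defn}\label{rigid.defn}
Let $\alpha,\gamma,\delta\in N(K)$ be pseudoeffective.
\begin{enumerate}
\item $\delta$ is {\it thick} if $\{\beta: 0\preceq\beta\preceq\delta\}$ spans an infinite dimensional subspace.
\item $\alpha$ {\it attracts} $\gamma$ if there is an $\omega\in N(K)$ with the following property. For every $s>0$ there is a $t>0$ such that $\omega+t\alpha\succeq s\gamma$.
\item $\alpha$ is {\it rigid} if there is a thick $\delta$ such that $\alpha$ attracts no thick $\gamma\preceq\delta$.
\end{enumerate}
Order isomorphisms preserve all three notions. If $\alpha$ is rigid and $0\preceq\alpha'\preceq m\alpha$ for some $m>0$, then $\alpha'$ is rigid. An effective divisor is called {\it rigid} if its class is.
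\end{defn}

\begin{lem}\label{thick.lem}
A class $\delta$ is thick iff $\delta\succeq[D]$ for some $D>0$. If moreover $\delta\preceq[E_y]$ for a closed point $y$ of a model, then $D\leq E_y$.
\end{lem}

Proof. Assume that $\delta\succeq[D]$, where $D>0$ and $mD$ is Cartier on $X$. The classes $\frac1m[E_x]$ for $x\in\supp D$ lie between $0$ and $\delta$. There are infinitely many of them, and they are linearly independent by (\ref{exc.lem}.1).

Conversely, let $\delta$ be thick and living on a good model $X$. The classes of exceptional divisors over $X$ have finite codimension in $N(K)$. So the span in (\ref{rigid.defn}.1) contains $[B]$ for some exceptional $B\neq 0$. Then $m\delta\pm[B]\succeq 0$ for $m\gg 1$. By (\ref{exc.lem}), $m\delta\succeq[B^+]$ and $m\delta\succeq[B^-]$, and one of $B^+,B^-$ is nonzero.

Finally let $y\in X$ and $[D]\preceq[E_y]$. Intersecting with $H^{n-1}$, for $H$ ample on $X$, shows that $D$ is exceptional over $X$. Thus $E_y-D\geq 0$ by (\ref{exc.lem}.1). \qed

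\begin{prop}\label{rigid.prop}
A rigid class $\alpha$ contains exactly one effective divisor $D(\alpha)$. If $0\preceq\alpha'\preceq\alpha$ then $D(\alpha)=D(\alpha')+D(\alpha-\alpha')$.
\end{prop}

Proof. Let $\delta$ be as in (\ref{rigid.defn}.3) and pick $D_0>0$ with $\delta\succeq[D_0]$. Take a good model $X$ on which $\alpha$ and $D_0$ live, and a point $x\in\supp D_0$. A small positive multiple of $[E_x]$ is thick and $\preceq\delta$. So $\alpha$ does not attract $[E_x]$.

Let $M$ be a Cartier divisor on $X$ whose class is a positive multiple of $\alpha$. Suppose that $h^0(X,tM+H)$ is unbounded as $t\to\infty$, for some Cartier divisor $H$. Then, for every $s$, some $\OO_X(tM+H)$ has a nonzero section that vanishes to order $s$ at $x$. Hence $[H]+t[M]\succeq s[E_x]$, a contradiction.

By (\ref{bounded.cor}), $\alpha$ therefore contains exactly one effective divisor that lives on $X$. By (\ref{exc.lem}.2) it contains no others. The last assertion follows from uniqueness, since $\alpha'$ and $\alpha-\alpha'$ are rigid. \qed
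\medskip

In particular, rigid divisors satisfy $D'\leq D$ iff $[D']\preceq[D]$. Next we produce many of them.

\begin{defn}\label{pencil.defn}
A {\it pencil} is a subfield $k\subset F\subset K$ of transcendence degree 1 that is algebraically closed in $K$. Let $C_F$ be its smooth, projective curve. On every sufficiently high model we have a morphism $\pi_F:X\to C_F$ with connected fibers. The divisors $F_c:=\pi_F^*(c)$ for $c\in C_F(k)$ are the {\it members} of $F$. Their common class is denoted by $[F]$.

Each $h\in K\setminus k$ lies in a unique pencil $F(h)$. Both $\dv(h)^+$ and $\dv(h)^-$ are sums of members of $F(h)$.
\end{defn}

\begin{lem}\label{examples.lem}
Let $X$ be a good model. A divisor $B>0$ is rigid if
\begin{enumerate}
\item either $B$ is exceptional over $X$,
\item or $B$ lives on $X$, and its support is a proper subset of a fiber of a morphism $\pi_F:X\to C_F$.
\end{enumerate}
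\end{lem}

Proof. Choose $y\in X$ outside the image of $\supp B$, and take $\delta=[E_y]$ in (\ref{rigid.defn}.3). Fix $0<D\leq E_y$ and $\omega\in N(K)$. By (\ref{thick.lem}), it suffices to bound the numbers $s$ such that
$$
\omega+t[B]-s[D]\succeq 0\quad\mbox{for some } t>0.
$$
Note that $B$ and $D$ do not meet.

In case (1) we may increase $\omega$ to an ample class on $X$. Then (\ref{exc.lem}) gives $\omega\succeq[(tB-sD)^-]=s[D]$, which bounds $s$.

In case (2), replace $X$ by a higher good model on which $D$ and $\omega$ live; the assumption on $B$ still holds. Let $A$ be ample on $X$ and set $\langle P,Q\rangle:=P\cdot Q\cdot A^{n-2}$. Distinct prime divisors pair nonnegatively, and positively if they intersect. A fiber of $\pi_F$ is connected and pairs to $0$ with each of its components. By Zariski's lemma, the pairing is negative definite on the span of the components of $B$.

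So there is a $\Theta$ in this span with $\langle A+\Theta,P\rangle=0$ for every component $P$ of $B$. Write $\Theta=\Theta_1-\Theta_2$, where the $\Theta_i$ are effective on $X$ and have no common components. If $\Theta_2\neq 0$ then
$$
0>-\langle A,\Theta_2\rangle=\langle\Theta,\Theta_2\rangle=\langle\Theta_1,\Theta_2\rangle-\langle\Theta_2,\Theta_2\rangle>0.
$$
Thus $\Theta\geq 0$. Hence the functional $\langle A+\Theta,\cdot\rangle$ is zero on the components of $B$ and positive on every other prime divisor of $X$. It is then nonnegative on pseudoeffective classes, so $s\leq\langle A+\Theta,\omega\rangle/\langle A+\Theta,D\rangle$. \qed

\begin{cor}\label{span.cor}
Every member of a pencil is the sum of two nonzero rigid divisors. The rigid classes span $N(K)$.
\end{cor}

Proof. Take a model on which $\pi_F$ is a morphism, a point $x\in\supp F_c$, and a higher good model $X'$ on which $E_x$ lives. Let $t>0$ be the largest number such that $tE_x\leq F_c$. On $X'$, each of $tE_x$ and $F_c-tE_x$ omits a component of the fiber. Both are rigid by (\ref{examples.lem}.2).

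Next let $X$ be good. Then $N(K)$ is spanned by the effective exceptional divisors, which are rigid, and by the very ample divisors on $X$. In a very ample linear system choose $H_0,H_1$ without common components, and write $H_0-H_1=\dv(h)$. Then
$$
H_0=\dv(h)^++\min(H_0,H_1).
$$
The first term is a sum of members of $F(h)$, and the second is exceptional. \qed

\section{Pencils and their members}\label{pencil.sec}

\begin{defn}\label{pres.defn}
A {\it presentation} of $\gamma\in N(K)$ is a finite, nonempty list $A$ of nonzero rigid classes whose sum is $\gamma$. It gives a divisor $D(A):=\sum_{\alpha\in A}D(\alpha)>0$ of class $\gamma$.

Presentations $A_1,\dots,A_r$, possibly of different classes, {\it meet} if there are entries $\alpha_j\in A_j$ and a nonzero $\beta\succeq 0$ such that $\beta\preceq\alpha_j$ for every $j$. This condition involves only the order.

It holds iff the divisors $D(A_j)$ meet. Indeed, given $\beta$, we have $0<D(\beta)\leq D(A_j)$ by (\ref{rigid.prop}). Conversely, a common point of the $D(A_j)$ lies on some $D(\alpha_j)$ for each $j$, and we can take $\beta=[\min_jD(\alpha_j)]$.
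\end{defn}

\begin{lem}\label{vertical.lem}
Let $D\geq 0$ live on a model where $\pi_F$ is a morphism. If $D$ has degree $0$ on every curve contracted by $\pi_F$, then it is a nonnegative combination of members of $F$.
\end{lem}

Proof. Subtracting multiples of members, we may assume that $\supp D$ contains no fiber. If $D\neq 0$, some fiber intersects $\supp D$. Since this fiber is connected, it contains an irreducible curve that intersects $\supp D$ but is not contained in it. The degree of $D$ on this curve is positive, a contradiction. \qed

\begin{prop}\label{pencil.prop}
For $\gamma\in N(K)$ the following are equivalent.
\begin{enumerate}
\item $\gamma$ has infinitely many presentations, no two of which meet.
\item $\gamma=\lambda[F]$ for a pencil $F$ and some $\lambda>0$.
\end{enumerate}
In this case $F$ is unique, and every effective divisor of class $\gamma$ is a nonnegative combination of members of $F$.
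\end{prop}

Proof. (2) implies (1) by (\ref{span.cor}). If (2) holds, then the curves contracted by $\pi_F$ are those of $\gamma$-degree $0$. So $F$ is unique, and the last claim follows from (\ref{vertical.lem}).

Assume (1), and let $\gamma$ live on a good model $X$. By (\ref{exc.lem}.2) the presentations give pairwise disjoint divisors $D_1,D_2,\ldots>0$ on $X$. Choose one component of each and apply (\ref{bps.thm}). After renumbering, $\supp D_1$ contains a fiber of a morphism $\pi_F:X\to C_F$. So the components of the other $D_i$ lie in fibers. Each fiber has finitely many components, hence it is disjoint from some $D_i$. Thus $\gamma$ has degree $0$ on the curves contracted by $\pi_F$, and (\ref{vertical.lem}) gives (2). \qed
\medskip

Now let $\Phi:N(K)\to N(L)$ be an order isomorphism. Then $N(L)$ is infinite dimensional, so $\dim L\geq 2$. For a rigid divisor $D$, let $\Phi(D)$ be the rigid divisor of class $\Phi[D]$.

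\begin{cor}\label{members.cor}
There are a bijection $F\mapsto F'$ from the pencils of $K$ to those of $L$, rational numbers $\lambda_F>0$, and bijections $\phi_F:C_F(k)\to C_{F'}(l)$ with the following properties.
\begin{enumerate}
\item If $F_c=\sum_iD_i$ with $D_i$ rigid, then $\sum_i\Phi(D_i)=\lambda_FF'_{\phi_F(c)}$.
\item A finite collection of members and rigid divisors meets iff the corresponding collection for $L$ meets.
\end{enumerate}
\end{cor}

Proof. By (\ref{pencil.prop}), the formula $\Phi[F]=\lambda_F[F']$ defines $F'$ and $\lambda_F$.

A presentation $A$ of $\gamma=\lambda[F]$ has $D(A)=\sum_ct_cF_c$, where $t_c\geq 0$ and $\sum t_c=\lambda$. Every $\lambda F_c$ arises in this way (\ref{span.cor}). So only one $t_c$ is nonzero iff any two presentations of $\gamma$ that meet $A$ also meet each other. Two presentations with this property belong to the same $c$ iff they meet. Both conditions are preserved by $\Phi$. This defines $\phi_F$ and proves (1). Then (2) follows from (\ref{pres.defn}). \qed

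\section{From pencils to fields}\label{field.sec}

For a list of pencils $I=(F_1,\dots,F_r)$, let $X_I\subset\prod_iC_{F_i}(k)$ be the set of tuples whose members meet. It is the image of any sufficiently high model under $(\pi_{F_1},\dots,\pi_{F_r})$, hence it is Zariski closed. For pencils of $L$ we write $Y_{I'}$.

\begin{prop}\label{field.prop}
Let $K/k$ and $L/l$ have dimension $\geq 2$. Let $F\mapsto F'$ be a bijection between their pencils, and $\phi_F:C_F(k)\to C_{F'}(l)$ bijections that map every $X_I$ onto $Y_{I'}$. Then all of these are induced by a field isomorphism $\psi:K\perf\cong L\perf$.
\end{prop}

Proof. For $h\in K\setminus k$, let $U_h\subset C_{F(h)}(k)$ be the complement of the poles of $h$. Set
$$
V_h:=\phi_{F(h)}(U_h)\quad\mbox{and}\quad \tilde h:=h\circ\phi_{F(h)}^{-1}:V_h\to k.
$$
Then $V_h$ is a cofinite subset of a curve over $l$, and $\tilde h$ is surjective with finite fibers. Below, {\it definable} means constructible over $l$; see (\ref{def.say}).

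We repeatedly use the following observation. Let $x,y\in K$ be algebraically independent over $k$, and let $z=x*y$ where $*$ is one of $+,-,\times$. Put $I=(F(x),F(y),F(z))$. The map to $C_{F(x)}\times C_{F(y)}$ is surjective, so every $(c,d)\in U_x\times U_y$ extends to some $(c,d,e)\in X_I$. For any such extension,
$$
e\in U_z\quad\mbox{and}\quad z(e)=x(c)*y(d).
\eqno{(\ref{field.prop}.1)}
$$

\medskip
{\it Claim \ref{field.prop}.2.} For any $x,y\in K\setminus k$, the set
$$
R(x,y):=\{(c,d)\in V_x\times V_y:\tilde x(c)=\tilde y(d)\}
$$
is definable.
\medskip

Proof. If $x,y$ are independent, take $z=x-y$. By (\ref{field.prop}.1), $R(x,y)$ is the projection of $Y_{I'}\cap\bigl(V_x\times V_y\times\tilde z^{-1}(0)\bigr)$. In general, choose $w$ outside $F(x)\cup F(y)$. Then $R(x,y)$ is the composite of the relations $R(x,w)$ and $R(w,y)$. \qed

\medskip
{\it Claim \ref{field.prop}.3.} There is a field isomorphism $\sigma:k\cong l$ such that every $\sigma\circ\tilde h:V_h\to l$ is definable.
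\medskip

Proof. Fix independent $x,y$. The map $\tilde x$ identifies $k$ with the quotient $V_x/R(x,x)$, hence with a definable set. Under this identification every $\tilde h$ is definable, by (\ref{field.prop}.2). For $z=x*y$, the graph of the operation $*$ on $k$ is the image of $Y_{I'}\cap(V_x\times V_y\times V_z)$ under $(\tilde x,\tilde y,\tilde z)$. So $k$ is an infinite field definable in $l$. By (\ref{def.say}.3) it is definably isomorphic to $l$. \qed
\medskip

Outside a finite set, $\sigma\circ\tilde h$ agrees with a unique element $\psi(h)$ of the perfect closure of $F(h)'$; see (\ref{def.say}.2). On $k$ we set $\psi:=\sigma$.

We check that $\psi:K\to L\perf$ is a homomorphism. Let $h_3=h_1*h_2$, and let $I$ list the pencils of the nonconstant $h_j$. A general point $p$ of a model of $L$ gives a point of $Y_{I'}$ whose coordinates avoid any prescribed finite sets. The corresponding point of $X_I$ is the image of a point $p_0$ of a model of $K$. The $h_j$ are regular at $p_0$, and $\psi(h_j)(p)=\sigma(h_j(p_0))$. Thus $\psi(h_3)=\psi(h_1)*\psi(h_2)$ holds at $p$, hence identically.

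Extend $\psi$ to $K\perf$. It maps $F\perf$ into $(F')\perf$. This inclusion gives a surjection $u_F:C_{F'}(l)\to C_F(k)$ such that $\psi(h)=\sigma\circ h\circ u_F$. Apply this to finitely many $h\in F$ that embed an open subset of $C_F$ into affine space. We get that $u_F=\phi_F^{-1}$ outside a finite set. So $u_F$ has separable degree 1, that is, $\psi(F\perf)=(F')\perf$. The pencils cover $L$, hence $\psi$ is an isomorphism.

It remains to show that $u_F=\phi_F^{-1}$ everywhere. Composing with $\psi^{-1}$, we may assume that $K=L$, that $F'=F$, and that each $\phi_F$ moves only finitely many points. Suppose that $c^*:=\phi_F(c)\neq c$. Choose $x\in F$ with distinct, finite values at $c$ and $c^*$. Choose $y$ independent of $x$, and set $z=x+y$. Take a general $d\in U_y$ and extend it to $(c,d,e)\in X_I$. By (\ref{field.prop}.1), $e$ is also general, so $d$ and $e$ are not moved. Hence $(c^*,d,e)\in X_I$, and $x(c^*)=z(e)-y(d)=x(c)$. This is a contradiction. \qed

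\section{Order isomorphisms}\label{order.sec}

\begin{say}[Proof of (\ref{cone.thm})]\label{cone.pf}
Let $\psi$ be given by (\ref{members.cor}) and (\ref{field.prop}), and replace $\Phi$ by $\psi_*^{-1}\circ\Phi$. Now $K=L$, $F'=F$, and every $\phi_F$ is the identity. We need to prove that $\Phi$ is a scalar.

\medskip
{\it Claim \ref{cone.pf}.1.} If $D$ is rigid, then $v(D)>0$ iff $v(\Phi(D))>0$.
\medskip

Proof. Let $D$ and $\Phi(D)$ live on $X$. It is enough to show that their supports on $X$ agree.

Given a closed point $x\in X$, choose a nondegenerate embedding $X\subset\PP^r$ such that $x=(1{:}0{:}\cdots{:}0)$, and set $h_i:=x_i/x_0$. Take $X'\to X$ on which the pencils $F(h_i)$ give morphisms. The common zero set of $h_1,\dots,h_r$ on $X'$ is the preimage of $x$. Fix a point $x'$ of this preimage, and take the member of each $F(h_i)$ through $x'$. The intersection of these members contains $x'$ and lies over $x$. So they meet an effective divisor that lives on $X$ iff its support contains $x$. The claim follows from (\ref{members.cor}.2). \qed
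\medskip

By (\ref{rigid.prop}), $\Phi$ is an order isomorphism of the set of rigid divisors. It commutes with positive scalars and with effective differences. It also commutes with $\min$, since the minimum of two rigid divisors is rigid. Let $D,D'$ be rigid and $t\in\Q_{>0}$. Since $(D-tD')^+=D-\min(D,tD')$, we get
$$
\Phi\bigl((D-tD')^+\bigr)=\bigl(\Phi(D)-t\Phi(D')\bigr)^+.
$$
By (\ref{cone.pf}.1), this shows that
$$
v(D)>t\,v(D')\quad\Leftrightarrow\quad v(\Phi(D))>t\,v(\Phi(D')).
\eqno{(\ref{cone.pf}.2)}
$$

Given $v$, choose $h$ with $v(h)>0$. Then $v$ is positive on a member of $F(h)$, hence on some rigid $D'$. So, by (\ref{cone.pf}.1--2), there is a $\mu_v>0$ such that $v(\Phi(D))=\mu_v\,v(D)$ for every rigid $D$.

By (\ref{members.cor}.1), $\mu_v=\lambda_F$ whenever $v$ is positive on a member of $F$. Any two pencils have members that meet, and some $v$ is positive on both of these members. Thus all the $\lambda_F$ and all the $\mu_v$ equal one number $\lambda$. Hence $\Phi(D)=\lambda D$ for every rigid $D$, and $\Phi=\lambda$ by (\ref{span.cor}).

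For uniqueness, let $\theta$ be an automorphism of $K\perf$ that acts on $N(K)$ as a scalar $\mu>0$. By (\ref{rigid.prop}), $\theta_*D=\mu D$ for rigid divisors, hence for members of pencils. So $\dv(\theta(h))=\mu\dv(h)$ for every $h\neq 0$. The value group of $v$ on $K\perf$ is $\Z$ in characteristic $0$ and $\Z[1/p]$ in characteristic $p$. Multiplication by $\mu$ is an automorphism of it. After composing with a power of Frobenius we therefore have $\mu=1$. Then $\theta(h)=a_hh$ with $a_h\in k^\times$. For nonconstant $h$, the equation $a_{h+1}(h+1)=a_hh+1$ forces $a_h=1$. Thus $\theta$ is the identity. \qed
\end{say}

\section{Intersection numbers and nefness}\label{nef.sec}

We treat two settings together. Either $V=N(K)$ and $T=0$, or $k=\C$, $V=H^2(K)$ and $T\subset V$ consists of the classes of degree $0$ on every curve. In both cases $V=N(K)\oplus T$, and $T$ lives on every good model; see (\ref{T.say}).

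A quadratic form has {\it finite index} if the dimensions of its positive definite subspaces are bounded.

\begin{prop}\label{nef.prop}
Let $n\geq 3$ and $\eta=\pm1$. Let $\cC\subset V$ be a subset such that
\begin{enumerate}
\item $\cC$ and $T$ together span $V$, and
\item for all $\alpha_1,\dots,\alpha_{n-2}\in\cC$, the form $\beta\mapsto\eta\,(\beta^2\cdot\alpha_1\cdots\alpha_{n-2})$ on $V$ has finite index.
\end{enumerate}
Then either every element of $\cC$ has degree $\geq 0$ on every curve, or every element of $\cC$ has degree $\leq 0$ on every curve.
\end{prop}

Proof. All models in this proof are good.

\medskip
{\it Claim \ref{nef.prop}.3.} Let $\alpha_1,\dots,\alpha_{n-2}\in\cC$ live on $X$, and let $Z\subset X$ be a subvariety of codimension 2. Then $\eta\,(\alpha_1\cdots\alpha_{n-2}\cdot Z)\geq 0$.
\medskip

Proof. For every $r$ there is a model $X'\to X$ with distinct prime divisors $E_1,\dots,E_r$ that map onto $Z$. The push-forward of the cycle $E_i\cdot E_j$ is $m_{ij}Z$. Here $(m_{ij})$ is the intersection matrix of the corresponding exceptional curves over the normal, 2-dimensional local ring $\OO_{X,Z}$. It is negative definite, as one sees by pulling back to a resolution \cite[10.1]{kol13}. On the span of the $E_i$, the form in (2) has matrix $\eta\,(\alpha_1\cdots\alpha_{n-2}\cdot Z)\,m_{ij}$. If the claim fails, this is positive definite for every $r$. \qed
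\medskip

Take $\alpha,\alpha'\in\cC$ and irreducible curves $\Gamma,\Gamma'$ on a model $X$ where both classes live. Curves can be lifted to higher models, so it suffices to show that $(\alpha\cdot\Gamma)(\alpha'\cdot\Gamma')\geq 0$.

Choose an irreducible surface $S\subset X$ that contains $\Gamma$ and $\Gamma'$. Choose a model $X_1\to X$ with a prime divisor $E$ that maps onto $S$. Let $\bar E\to\bar S$ be the induced map of normalizations. Its general fiber $P$ has dimension $n-3$, and $A^{n-3}\cdot P>0$ for $A$ ample on $X_1$.

By (1), $A$ is a combination of elements of $\cC$ and of $T$. Pass to a higher model where these all live, and replace $E$ by its birational transform. This does not change $A^{n-3}\cdot P$. The classes in $T$ live on $X$, so they restrict to $0$ on $P$. Thus there are $\beta_1,\dots,\beta_{n-3}\in\cC$ such that
$$
d:=\beta_1\cdots\beta_{n-3}\cdot P\neq 0.
$$
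(If $n=3$ then $d=1$.)

Let $\bar\Gamma\subset\bar S$ be a curve over $\Gamma$. Its local ring is a DVR, so $\bar E\to\bar S$ is flat over an open set that meets $\bar\Gamma$. The scheme theoretic fiber over the generic point of $\bar\Gamma$ gives, by taking closures, an effective $(n-2)$-cycle $Z$. By flatness and the projection formula,
$$
\alpha\cdot\beta_1\cdots\beta_{n-3}\cdot Z=d\,(\alpha\cdot\bar\Gamma).
$$
Applying (\ref{nef.prop}.3) to the image of $Z$ in the model gives $\eta d\,(\alpha\cdot\Gamma)\geq 0$. In the same way $\eta d\,(\alpha'\cdot\Gamma')\geq 0$, with the same $d$. \qed

\begin{say}[Proof of (\ref{form.thm}) and (\ref{surf.cor})]\label{form.pf}
Let $\Phi$ multiply the form by $c$. Nef classes span $N(K)$. By the Hodge index theorem, for nef $\alpha_i$ the form $\beta^2\cdot\alpha_1\cdots\alpha_{n-2}$ has no positive definite subspace of dimension 2. So (\ref{nef.prop}) applies to $\cC=\Phi(\Nef(K))\subset N(L)$, where $\eta$ is the sign of $c$. After changing the sign of $\Phi$ if necessary, $\Phi(\Nef(K))\subset\Nef(L)$. Similarly, $\Phi^{-1}$ maps $\Nef(L)$ into $\Nef(K)$ or into $-\Nef(K)$. The second is impossible, since the nef cone contains no line.

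Thus $\Phi$ identifies the nef cones, and so $c>0$. By (\ref{dual.thm}) it is an order isomorphism. Now (\ref{form.thm}) follows from (\ref{cone.thm}).

In (\ref{surf.cor}) the nef cone is preserved by assumption. So (\ref{dual.thm}) and (\ref{cone.thm}) give $\Phi=\lambda\psi_*$ for a unique $\psi\in\Aut(K)$. Since $\psi_*$ is an isometry, $\lambda=1$. \qed
\end{say}

\section{Cohomology rings}\label{coh.sec}

In this section $k=\C$ and all models are smooth.

\begin{say}\label{T.say}
Let $H$ be ample on $X$. By the hard Lefschetz and Lefschetz $(1,1)$ theorems, the classes of curves span $H^{n-2}\cdot N^1(X)_\Q$. Moreover, the pairing $\beta\cdot\beta'\cdot H^{n-2}$ is nondegenerate on $H^2(X,\Q)$ and on $N^1(X)_\Q$. Therefore $H^2(X,\Q)$ is the orthogonal sum of $N^1(X)_\Q$ and of the space $T$ of classes of degree $0$ on all curves. The pairing is nondegenerate on $T$.

A birational morphism of smooth models adds only the classes of exceptional divisors to $H^2$. So $T=T_K$ is independent of $X$, and $H^2(K)=N(K)\oplus T_K$.
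\end{say}

\begin{lem}\label{T.lem}
Let $n\geq 3$ and $\tau,z\in H^2(K)$.
\begin{enumerate}
\item $\tau\in T_K$ iff the polynomial $w\mapsto\tau\cdot w^{n-1}$ vanishes on a subspace of finite codimension in $H^2(K)$.
\item If $z\cdot T_K=0$ in $H^4(K)$, then $z\in N(K)$.
\end{enumerate}
\end{lem}

Proof. If $\tau\in T_K$, the polynomial vanishes on $N(K)$. Otherwise, let $\tau$ live on $X$. By (\ref{T.say}) and polarization, $\tau\cdot H^{n-1}\neq 0$ for some very ample $H$. Since $n\geq 3$, for every $r$ we can find $r$ disjoint, smooth curves of class $H^{n-1}$. Blow them up and let $E_i$ be the exceptional divisors. Then
$$
\tau\cdot\bigl({\textstyle\sum} a_iE_i\bigr)^{n-1}=\pm(\tau\cdot H^{n-1})\,{\textstyle\sum} a_i^{n-1}.
$$
This defines a smooth hypersurface of degree $\geq 2$ in $\PP^{r-1}$. So it vanishes on no vector subspace of dimension $>r/2$. As $r$ is arbitrary, we get (1).

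For (2), write $z=z_0+\tau$ with $z_0\in N(K)$ and $\tau\in T_K$, and let $H$ be ample on a model where $z$ lives. Then $\tau\cdot\tau'\cdot H^{n-2}=z\cdot\tau'\cdot H^{n-2}=0$ for every $\tau'\in T_K$. Hence $\tau=0$. \qed

\begin{say}[Proof of (\ref{coh.thm})]\label{coh.pf}
Let $\Phi:H^*(K)\to H^*(L)$ be a graded isomorphism; we use only its even part. The top degree shows that $\dim L=n$, and that $\Phi$ multiplies intersection numbers by some $c\neq 0$. By (\ref{T.lem}.1), $\Phi(T_K)=T_L$. So $\Phi$ induces a linear bijection $\Psi:N(K)\to N(L)$ such that $\Phi(\alpha)-\Psi(\alpha)\in T_L$.

Since $T_K$ is finite dimensional, the Hodge index theorem shows that (\ref{nef.prop}) applies to $\Phi(\Nef(K))\subset H^2(L)$. If necessary, multiply $\Phi$ by $(-1)^j$ on $H^{2j}$. As in (\ref{form.pf}), $\Psi$ then identifies the nef cones. By (\ref{form.thm}), it remains to show that $\Psi$ multiplies the intersection form by $c$.

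Suppose that $z\cdot T_K=0$. Then $\Phi(z)\cdot T_L=0$, and $\Phi(z)=\Psi(z)$ by (\ref{T.lem}.2). Hence
$$
\Psi(z)\cdot\Psi(\alpha_2)\cdots\Psi(\alpha_n)=c\,(z\cdot\alpha_2\cdots\alpha_n)\quad\mbox{for all }\alpha_i\in N(K).
\eqno{(\ref{coh.pf}.1)}
$$
This applies to $z=[E_x]$ for any point $x$ of a model.

Let $\alpha$ be a very ample class on $X$ with $m:=\alpha^n\geq 2$. Let $x_1,\dots,x_m$ be the intersection points of $n$ general members of the linear system, and set $z:=\sum_i[E_{x_i}]$. Then $\nu:=\alpha-z$ is nef and $\nu^n=0$.

For $\beta=\sum a_i[E_{x_i}]$, formula (\ref{coh.pf}.1) gives
$$
\Psi(\beta)^2\cdot\Psi(\nu)^{n-2}=-c\,{\textstyle\sum} a_i^2.
$$
Since $\Psi(\nu)$ is nef and $m\geq 2$, the Hodge index theorem implies that $c>0$.

Every term in the expansion of $(\nu+z)^n-\nu^n$ contains $z$. So (\ref{coh.pf}.1) also gives
$$
\Psi(\alpha)^n=\Psi(\nu)^n+c\,(\alpha^n-\nu^n)\geq c\,\alpha^n.
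$$
By scaling and continuity, $\Psi(\alpha)^n\geq c\,\alpha^n$ for every nef $\alpha$. The same argument for $\Phi^{-1}$ gives the opposite inequality. On each model the nef cone has nonempty interior, so $\Psi(\alpha)^n=c\,\alpha^n$ for every $\alpha\in N(K)$. \qed
\end{say}

\section{Good models and other ancillary results}\label{anc.sec}

\begin{say}[Purely inseparable extensions]\label{insep.say}
Let $K'/K$ be a finite, purely inseparable extension, so $(K')^q\subset K$ for some power $q$ of the characteristic. Normalization in $K'$ matches the models of $K$ with those of $K'$. Pull-back then identifies $\Div(K)$ with $\Div(K')$ and $N(K)$ with $N(K')$. It preserves the cones and multiplies the form by $[K':K]$.

An isomorphism $\psi:K\perf\cong L\perf$ maps $k$ to $l$, since the constants are exactly the elements that have $m$th roots for every $m$. For large $q$, the extension $L/\psi(K^q)$ is finite and purely inseparable. So $\psi$ induces isomorphisms $\psi_*$ on $\Div$ and on $N$, and $\psi_*\dv(h)=\dv(\psi(h))$. Members of pencils go to positive multiples of members. Frobenius acts as multiplication by the characteristic.
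\end{say}

\begin{say}[Good models]\label{good.say}
In characteristic $0$, a model $X$ is {\it good} if it is smooth; we then set $Y:=X$ and $G:=\{1\}$. In positive characteristic, $X$ is {\it good} if there are a smooth, projective variety $Y$, a finite group $G$ acting on $Y$, and a finite, surjective, purely inseparable morphism $Y/G\to X$. Let $g:Y\to X$ be the composite. Taking norms and $q$th powers shows that $X$ is $\Q$-factorial, and that every $G$-invariant $\Q$-divisor on $Y$ is pulled back from $X$.

Every model $X_0$ is dominated by a good one. In characteristic $0$ this is Hironaka's theorem. In general, de Jong \cite[7.3]{dj} gives a smooth, projective $Y$ with an action of a finite group $G$, and a $G$-invariant alteration $Y\to X_0$, such that $k(Y)^G/K$ is purely inseparable. Set $W:=Y/G$. Let $X$ be the space $|W|$ with the sheaf of rings $\OO_W\cap K$, which contains $\OO_W^q$ for some $q$. This is a good model, and $W\to X_0$ factors through it.
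\end{say}

The next theorem is due to Nakayama \cite[V.1.12]{nak} in characteristic $0$, where one may assume that $k=\C$. In positive characteristic it is due to Cascini--Hacon--Musta\c{t}\u{a}--Schwede \cite[1.1]{chms}. Recall that the negative part $N_\sigma(M)$ is an effective $\R$-divisor. It satisfies $N_\sigma(M)\leq\Delta$ for every effective $\R$-divisor $\Delta\equiv M$.

\begin{thm}\label{nak.thm}
Let $M$ be a pseudoeffective Cartier divisor on a smooth, projective variety $Y$. Then either $M\equiv N_\sigma(M)$, or there is an ample $A$ such that $h^0(Y,tM+A)$ is unbounded as $t\to\infty$. \qed
\end{thm}

\begin{cor}\label{bounded.cor}
Let $M$ be a pseudoeffective Cartier divisor on a good model $X$. Assume that $h^0(X,tM+H)$ is bounded as $t\to\infty$, for every Cartier divisor $H$. Then exactly one effective $\Q$-divisor on $X$ is numerically equivalent to $M$.
\end{cor}

Proof. For $A$ ample on $Y$, the torsion free sheaf $g_*\OO_Y(A)$ embeds into some $\OO_X(H)^{\oplus r}$. So $h^0(Y,tg^*M+A)$ is bounded. By (\ref{nak.thm}), $\Delta:=N_\sigma(g^*M)$ is the only effective $\R$-divisor in the class of $g^*M$. In particular it is $G$-invariant. The effective divisors in this class that are supported on $\supp\Delta$ form a rational polyhedron. This polyhedron is a single point, so $\Delta$ is rational. Thus $\Delta=g^*D$ for an effective $\Q$-divisor $D\equiv M$. Uniqueness on $Y$ gives uniqueness on $X$. \qed
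\medskip

The following is a special case of a theorem of Bogomolov--Pirutka--Silberstein \cite[1.1]{bps}, which extends work of Totaro and of Pereira.

\begin{thm}\label{bps.thm}
Let $X$ be a normal, projective variety with infinitely many pairwise disjoint prime divisors $P_i$. Then there is a morphism with connected fibers from $X$ onto a smooth, projective curve, such that all but finitely many $P_i$ are supports of fibers. \qed
\end{thm}

Next is the duality theorem of Boucksom--Demailly--P\u{a}un--Peternell \cite[2.2]{bdpp}. For arbitrary characteristic see \cite[2.22]{fl} and \cite[Sec.5]{das}.

\begin{thm}\label{dual.thm}
A class $\alpha\in N(K)$ is pseudoeffective iff $\alpha\cdot\beta_1\cdots\beta_{n-1}\geq 0$ for all nef classes $\beta_1,\dots,\beta_{n-1}\in N(K)$. \qed
\end{thm}

\begin{say}[Definable sets]\label{def.say}
Over an algebraically closed field $l$, the definable sets are the constructible ones. They are closed under Boolean operations and projections. A map is definable if its graph is. We use three facts; see \cite[Chap.4]{poizat}.
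\begin{enumerate}
\item The quotient of a definable set by a definable equivalence relation can be realized as a definable set, with a definable quotient map.
\item A definable function from a cofinite subset of an irreducible curve $C$ to $l$ agrees, outside a finite set, with a unique element of $l(C)\perf$.
\item (Poizat \cite[4.15]{poizat}) Every infinite field that is definable in $l$ is definably isomorphic to $l$.
\end{enumerate}
\end{say}

\end{document}
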